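\documentclass[10pt, a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[linktocpage]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\B}{\mathcal{B}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\numberwithin{equation}{section}

\title{The Bass--Quillen conjecture over perfect rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that finitely generated projective modules over a polynomial ring over a perfect ring of characteristic $p$ are extended from the ground ring, however singular that ring is. In particular, every counterexample to the Hermite ring conjecture in positive characteristic is killed by a power of Frobenius.
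\end{abstract}

\maketitle

\section{Introduction}

All rings in this article are commutative and all projective modules are finitely generated. We write $R[t]$ for the polynomial ring $R[t_1,\ldots,t_n]$, and we call an $R[t]$-module \emph{extended} if it is obtained from an $R$-module by base change. The Bass--Quillen conjecture states that all projective $R[t]$-modules are extended if $R$ is regular. For regular rings containing a field this was proved by Quillen, Suslin, Lindel, and Popescu \cite{QUILLEN, SUSLIN, LINDEL, POPESCU}. For singular rings the conclusion is false, as line bundles over a cusp already show. Lam's Hermite ring conjecture predicted that it remains true for stably free modules (see \cite[Proposition~V.3.4]{LAM} and \cite[p.~114]{SWAN}), but Sch\"appi has found a counterexample in characteristic $2$ \cite{SCHAEPPI}.

That counterexample is built from an element of the ground field which is not a square. One may therefore ask how much of the failure of homotopy invariance in characteristic $p$ is caused by missing $p$-th roots. We will show that all of it is. Recall that an $\Fp$-algebra is \emph{perfect} if its Frobenius endomorphism is bijective.

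\begin{thm}\label{thm:main}
Let $R$ be a perfect $\Fp$-algebra and let $A$ be a smooth $R$-algebra, for example $A=R$. Then every projective $A[t_1,\ldots,t_n]$-module is extended from $A$.
\end{thm}

No finiteness or regularity condition is imposed on $R$, and no roots of the variables $t_i$ are adjoined. The theorem was known for perfect fields by \cite{LINDEL}, for valuation rings by work of Lequain--Simis \cite{LEQUAIN_SIMIS} and Guo--Liu \cite{GUO_LIU}, and in rank one by the theory of seminormality \cite{SWAN_SEMINORMAL}. Its stable form, the $K$-regularity of $A$, is due to Antieau, Mathew, and Morrow \cite{AMM}. Sch\"appi's example shows that for singular rings one cannot in general pass from a stable isomorphism to an actual one.

It follows that a projective module over $R[t]$, for an \emph{arbitrary} $\Fp$-algebra $R$, becomes extended after applying a power of Frobenius to its coefficients. In \S\ref{section:extended} we also deduce the analogue of Theorem~\ref{thm:main} for $\GL_r$, a version for perfectoid rings, and the freeness of projective $R((s))$-modules for perfect henselian local rings $R$.

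We obtain Theorem~\ref{thm:main} from a version of Lindel's theorem for singular varieties, which holds in every characteristic. For $b\in R$ we write $P(bt)$ for the base change of an $R[t]$-module $P$ along the substitution $t_i\mapsto bt_i$.

\begin{thm}\label{thm:uniform}
Let $R$ be an equidimensional algebra of finite type over a perfect field and let $c\in R$ be an element such that $R[1/c]$ is smooth. For each $n$ there exists an integer $N$ such that $P(c^Nt)$ is extended for every projective $R[t_1,\ldots,t_n]$-module $P$.
\end{thm}

If $N$ is allowed to depend on $P$, this follows from the work of Lindel and Quillen. The point is that one exponent works for all modules. Over a perfect ring, Frobenius then shrinks the exponent to any positive number. This way of using a uniform bound is borrowed from the proof of Faltings' almost purity theorem in characteristic $p$ (see \cite[\S 3.5]{GABBER_RAMERO}). The reduction is carried out in \S\ref{section:rescaling}.

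The uniform bound rests on two ingredients. The first is a transfer construction: after rescaling, a cohomology class supported away from $t=0$ is pulled back from a smooth variety, see \S\ref{section:transfer}. As in the proofs of Lindel's theorem and of the Gersten conjecture, we descend the class along an \'etale map which embeds its support. We separate the sheets of this map with a determinant of divided differences, a device familiar from the proof that the Jacobian lies in the conductor (compare \cite{LIPMAN_SATHAYE}). The second ingredient is the obstruction theory of Morel \cite{MOREL} and of Asok, Hoyois, and Wendt \cite{AHW_I, AHW_II}, see \S\ref{section:bound}. It is only available for smooth varieties. We can use it because our modules are trivialized near $t=0$, so that after rescaling they are trivialized near the singular locus.

\section{The rescaling}\label{section:rescaling}

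In this section we reduce Theorem~\ref{thm:main} to an explicit form of Theorem~\ref{thm:uniform}, which will be proved in the two following sections. Note that $P(bb^{\prime}t)$ is extended whenever $P(bt)$ is. We will often use Quillen patching: a projective $R[t]$-module is extended if its localization at each maximal ideal of $R$ is extended (see \cite{QUILLEN} and \cite[\S V.1]{LAM}).

The elements for which we will prove an explicit bound are of the kind considered by Elkik \cite{ELKIK}.

\begin{dfn}\label{dfn:jacobian}
Let $k$ be a perfect field, let $R=k[z_1,\ldots,z_m]/I$, and write $m=d+e$. Suppose given $f_1,\ldots,f_e\in I$ and $h,\pi_1,\ldots,\pi_d\in k[z]$ such that $hI\subseteq(f_1,\ldots,f_e)$ and such that $R$ is a finite module over $k[\pi_1,\ldots,\pi_d]$. We call the image in $R$ of
\[
c=h\cdot\det\frac{\partial(f_1,\ldots,f_e,\pi_1,\ldots,\pi_d)}{\partial(z_1,\ldots,z_m)}
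\]
a \emph{Jacobian element of dimension $d$}.
\end{dfn}

\begin{lemma}\label{lemma:jacobian}
Let $R=k[z_1,\ldots,z_m]/I$ have dimension at most $d=m-e$.
\begin{enumerate}
\item[(a)] Suppose that $k$ has characteristic $p$, that $f_1,\ldots,f_e\in I$, and that $hI\subseteq(f_1,\ldots,f_e)$. Then $h\Delta$ is up to sign a Jacobian element of dimension $d$ for each $e\times e$ minor $\Delta$ of $\partial f/\partial z$.
\item[(b)] In any characteristic, if $R$ is smooth of dimension $d$ at a point $x$, then some Jacobian element of dimension $d$ does not vanish at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Noether normalization there are $y_1,\ldots,y_d\in k[z]$ such that $R$ is generated as a $k[y]$-module by finitely many elements $r_l$. Write each $z_ir_l$ as a combination of these generators, and let $D$ exceed the degrees in $y$ of all the coefficients. For a $d\times m$ matrix $\mu$ over $k$ we put $\pi_i=y_i^D+(\mu z)_i$. If $\alpha_i\geq D$, then the substitution $y_i^D=\pi_i-(\mu z)_i$ expresses $y^{\alpha}r_l$ as a $k[\pi]$-linear combination of elements $y^{\beta}r_{l^{\prime}}$ with $\lvert\beta\rvert<\lvert\alpha\rvert$. Thus $R$ is finite over $k[\pi]$.

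For (a), we choose $D$ divisible by $p$ and we let $\mu z$ be the list of those variables which are not involved in $\Delta$. For (b), there are $f_1,\ldots,f_e\in I$ which generate $I$ at $x$ and whose Jacobian matrix has rank $e$ at $x$. Hence there is a suitable $h$ with $h(x)\neq0$. In characteristic $p$ we conclude by (a). In characteristic $0$, the Jacobian determinant of $(f,\pi)$ at $x$ is a nonzero polynomial in $\mu$, so it is nonzero for some $\mu$ with entries in $k$.
\end{proof}

The next lemma says that over a perfect ring we can undo a sufficiently small rescaling. In this section $q$ and $Q$ denote powers of $p$.

\begin{lemma}\label{lemma:rescaling}
Let $R$ be a perfect $\Fp$-algebra, let $c\in R$, and let $J=\bigcup_q c^{1/q}R$. Let $A$ be a reduced $R$-algebra and let $P$ be a projective $A[t]$-module such that $P/JP$ is extended from $A/JA$. Then $P\cong P^{\prime}(c^{1/q}t)$ for some $q$ and some projective $A[t]$-module $P^{\prime}$.
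\end{lemma}

\begin{proof}
Let $P$ be the image of the idempotent matrix $E(t)$. Modulo $J$, the matrices $E(t)$ and $E(0)$ have isomorphic images. After bordering $E$ with zeros they are therefore conjugate modulo $J$ by some invertible matrix $\gamma$. After bordering once more we can replace $\gamma$ by $\gamma\oplus\gamma^{-1}$, which is a product of elementary matrices and thus lifts to $A[t]$. Conjugating by such a lift, we may assume that $E=\sum_{\alpha}E_{\alpha}t^{\alpha}$ with $E_{\alpha}\equiv0$ modulo $J$ for $\alpha\neq0$.

The finitely many entries of these $E_{\alpha}$ lie in $c^{1/q_0}A$ for some $q_0$. Choose $q>q_0\deg E$. For $\alpha\neq0$ we can then write $E_{\alpha}=c^{\lvert\alpha\rvert/q}E^{\prime}_{\alpha}$ with $E^{\prime}_{\alpha}\equiv0$ modulo $J$. Put $E^{\prime}_0=E_0$ and $E^{\prime}=\sum E^{\prime}_{\alpha}t^{\alpha}$, so that $E^{\prime}(c^{1/q}t)=E(t)$.

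It remains to check that $E^{\prime}$ is idempotent. The constant term of $(E^{\prime})^2-E^{\prime}$ is zero. For $\alpha\neq0$, the entries of its coefficient of $t^{\alpha}$ lie in $JA$ and are annihilated by $c^{\lvert\alpha\rvert/q}$. Since $JA$ is contained in the radical of $c^{\lvert\alpha\rvert/q}A$, these entries are nilpotent, hence zero.
\end{proof}

\begin{prop}\label{prop:reduction}
Suppose that the following statement is true.
\begin{enumerate}
\item[(U)] If $c$ is a Jacobian element of dimension $d$ in a ring $R$, then $P(c^{2(d+n)+3}t)$ is extended for every projective $R[t_1,\ldots,t_n]$-module $P$.
\end{enumerate}
Then Theorem~\ref{thm:main} holds.
\end{prop}

\begin{proof}
A perfect ring is the filtered union of the perfect closures of its finitely generated subrings. Since $A$ and the given module $P$ are finitely presented, we may assume that $R=\bigcup_QR_0^{1/Q}$ for a reduced finitely generated $\Fp$-algebra $R_0\neq0$, and that $A=A_0\otimes_{R_0}R$ for a smooth $R_0$-algebra $A_0$. By noetherian induction we may assume that the claim holds for all smooth algebras over all proper reduced quotients of $R_0$. By Quillen patching we may further assume that
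\[
A_0=R_0[w_1,\ldots,w_l]/(g_1,\ldots,g_b)
\]
and that some $b\times b$ minor $\Delta_1$ of $\partial g/\partial w$ is a unit in $A_0$.

Write $R_0=\Fp[z_1,\ldots,z_m]/I$, let $d_0=\dim R_0$, and let $e=m-d_0$. Being reduced, $R_0$ is smooth of dimension $d_0$ at some point. Thus there exist $f_1,\ldots,f_e\in I$, a polynomial $h$ with $hI\subseteq(f_1,\ldots,f_e)$, and an $e\times e$ minor $\Delta$ of $\partial f/\partial z$ such that $c=h\Delta$ is nonzero in $R_0$. With $J$ as in Lemma~\ref{lemma:rescaling}, the ring $R/J$ is the perfect closure of $R_0/\sqrt{cR_0}$, so $P/JP$ is extended. The ring $A$ is smooth over a reduced ring, hence reduced, and the lemma gives $P\cong P^{\prime}(c^{1/q}t)$.

The module $P^{\prime}$ is defined over $A_Q[t]$ for all large $Q$, where $A_Q=A_0\otimes_{R_0}R_0^{1/Q}$. Sending $z_i$ to $z_i^{1/Q}$ identifies $R_0^{1/Q}$ with $\Fp[z]/I$ and $c^{1/Q}$ with $h\Delta$. Hence $A_Q=\Fp[z,w]/(I,\tilde g)$ for suitable lifts $\tilde g$ of the $g_i$. We have $h\cdot(I,\tilde g)\subseteq(f,\tilde g)$, and since $f$ does not involve $w$, the Jacobian matrix of $(f,\tilde g)$ has a minor whose image in $A_Q$ is $\Delta\Delta_1$. Moreover, the dimension of $A_Q$ is at most $d=d_0+l-b$. By Lemma~\ref{lemma:jacobian}(a), the element $c^{1/Q}$ is a unit multiple of a Jacobian element of dimension $d$ in $A_Q$.

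It follows from (U) that $P^{\prime}(c^{N/Q}t)$ is extended, where $N=2(d+n)+3$ does not depend on $Q$. For $Q\geq Nq$ the element $c^{1/q}$ is a multiple of $c^{N/Q}$, so $P$ is extended.
\end{proof}

\section{The transfer}\label{section:transfer}

In this section and the next we fix the data of Definition~\ref{dfn:jacobian} and an integer $n\geq1$. Let $X=\Spec R\subseteq\A^m$ and $T=\A^d$, so that $\pi\colon X\rightarrow T$ is finite. Let $X^{\circ}\subseteq X$ be the open subset where $X$ is smooth of dimension $d$. It contains the locus $c\neq0$. For an open subset $U\subseteq T$ we put
\[
X_U=\pi^{-1}(U),\qquad Y_U=X_U\times\A^n,\qquad Y_U^{\circ}=(X_U\cap X^{\circ})\times\A^n.
\]
By a \emph{support over $U$} we mean a closed subset $Z\subseteq Y_U$ which is disjoint from the zero section $X_U\times0$. Let $\sigma\colon Y_U\rightarrow Y_U$ be given by $\sigma(x,t)=(x,c(x)^2t)$. If $Z$ is a support, then $\sigma^{-1}Z$ is a support which is contained in $Y_U^{\circ}$.

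Cohomology always means Nisnevich cohomology, and we write $H^j_Z(Y_U^{\circ},M)$ for cohomology with supports in $Z\cap Y_U^{\circ}$. Recall that an abelian sheaf $M$ on smooth $k$-schemes is \emph{strictly $\A^1$-invariant} if $H^i(V,M)\cong H^i(V\times\A^1,M)$ for all $i$ and all smooth $V$. The sheaf $\Gm$ is an example.

\begin{thm}[Morel]\label{thm:gersten}
Let $M$ be strictly $\A^1$-invariant, let $V$ be a smooth $k$-scheme, and let $Z\subseteq V$ be closed.
\begin{enumerate}
\item[(a)] We have $H^i_Z(V,M)=0$ if $i$ is less than the codimension of $Z$.
\item[(b)] Each class in $H^i_Z(V,M)$ comes from $H^i_{Z_1}(V,M)$ for a closed subset $Z_1\subseteq Z$ of codimension at least $i$ in $V$.
\item[(c)] For $i>0$, each class in $H^i(V,M)$ vanishes locally for the Zariski topology.
\end{enumerate}
\end{thm}

\begin{proof}
By \cite[Corollary~5.43]{MOREL}, both the Zariski and the Nisnevich cohomology of $M$ are computed by a flasque resolution whose $i$-th term is a direct sum over the points of codimension $i$. All three claims follow from this. The presentation lemma needed over finite fields is proved in \cite{HOGADI_KULKARNI}.
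\end{proof}

We would like to push classes forward along $\pi$, but a general $M$ does not come with transfers. We will construct the pushforward by excision, which requires $\pi$ to be in general position with respect to the support. To achieve this without changing $c$, we put $\pi$ in a family. Let $\Lambda$ be the affine space of $d\times m$ matrices, let $\pi_{\lambda}(x)=\pi(x)+\lambda x$, and map $X\times\Lambda$ to $T\times\Lambda$ by $(x,\lambda)\mapsto(\pi_{\lambda}(x),\lambda)$.

\begin{lemma}\label{lemma:family}
There exist an \'etale morphism $S\rightarrow T\times\Lambda$ which is an isomorphism over $T\times0$ and an open subscheme $\tilde X$ of $(X\times\Lambda)\times_{T\times\Lambda}S$ such that the projection $\tilde\pi\colon\tilde X\rightarrow S$ is finite and restricts to $\pi\colon X\rightarrow T$ over $T=T\times0\subseteq S$.
\end{lemma}

\begin{proof}
The locus $\Omega\subseteq X\times\Lambda$ where the map is quasi-finite is open and contains $X\times0$. By Zariski's main theorem, $\Omega$ is open in a finite $T\times\Lambda$-scheme $\bar\Omega$. Since $X$ is finite over $T$, it is open and closed in the restriction of $\bar\Omega$ to $\lambda=0$. Over the henselization of $T\times\Lambda$ along $\lambda=0$ it therefore lifts to an open and closed subscheme $\tilde X$ of $\bar\Omega$. The part of $\tilde X$ outside of $\Omega$ is closed and does not meet $\lambda=0$, so it is empty. All this descends to an \'etale neighbourhood $S$ of $T\times0$.
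\end{proof}

\begin{prop}\label{prop:transfer}
Let $Z$ be a support over $U$ and let $\xi\in H^j_Z(Y_U^{\circ},M)$. Suppose that $M$ is strictly $\A^1$-invariant and $j\geq2$, or that $M=\Gm$ and $j=1$. Then there exist
\begin{enumerate}
\item[(1)] an open subset $S^{\prime}\subseteq S$ containing $U$ and an affine space $H$;
\item[(2)] a morphism $\iota\colon Y_U\rightarrow V=S^{\prime}\times H$ with $\iota(x,0)=(\pi(x),0)$;
\item[(3)] a closed subset $Z^{\prime}\subseteq V$, disjoint from $S^{\prime}\times0$, with $\iota^{-1}Z^{\prime}\subseteq\sigma^{-1}Z$;
\item[(4)] a class $\theta\in H^j_{Z^{\prime}}(V,M)$ such that $\iota^{\ast}\theta=\sigma^{\ast}\xi$ in $H^j_{\sigma^{-1}Z}(Y_U^{\circ},M)$.
\end{enumerate}
\end{prop}

\begin{proof}
Using Theorem~\ref{thm:gersten}(b) and taking the closure in $Y_U$, we can shrink $Z$ so that $\dim Z\leq d+n-j$. In this proof all points are geometric points.

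\emph{Step 1: the morphisms.} Let $F=(f_1,\ldots,f_e,\pi_1,\ldots,\pi_d)$. Choose a square matrix $G(z,z^{\prime})$ of polynomials with $F(z)-F(z^{\prime})=G(z,z^{\prime})(z-z^{\prime})$ and let $\varepsilon(z,z^{\prime})=h(z)\det G(z,z^{\prime})$. Since $G(z,z)$ is the Jacobian matrix of $F$ and $f$ vanishes on $X$, we have
\begin{equation}\label{eqn:epsilon}
\varepsilon(x,x)=c(x),\qquad\varepsilon(x,x^{\prime})=0\quad\text{if $x\neq x^{\prime}$ and $\pi(x)=\pi(x^{\prime})$}
\end{equation}
for $x,x^{\prime}\in X$. Let $H$ be the affine space of $n$-tuples $u$ of polynomials in $m$ variables of degree at most $\max(1,\deg\varepsilon)$.

A point $w\in\tilde X$ has an image $(x,\lambda)$ in $X\times\Lambda$. Let $a(w)$ be the value at $x$ of $h$ times the Jacobian determinant of $(f,\pi_{\lambda})$. The function $a$ restricts to $c$ on $X\subseteq\tilde X$. Where $h\neq0$, the scheme $X$ is cut out by $f$. Therefore, if $a(w)\neq0$, then $\tilde\pi$ is \'etale at $w$ and $x\in X^{\circ}$.

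Let $S^{\prime}\subseteq S$ be the complement of the image of the closed set $\{w\mid x\notin X_U\}$. It is open and contains $U$. Put $V=S^{\prime}\times H$ and $W=\tilde\pi^{-1}(S^{\prime})\times H$, and let $\varphi\colon W\rightarrow V$ be the finite morphism induced by $\tilde\pi$. We define
\begin{align*}
\rho&\colon W\rightarrow Y_U,&\rho(w,u)&=\bigl(x,a(w)u(x)\bigr),\\
s&\colon Y_U\rightarrow W,&s(x,t)&=\bigl(x,\varepsilon(x,-)\,t\bigr),
\end{align*}
and $\iota=\varphi s$. From \eqref{eqn:epsilon} we get $\rho s=\sigma$.

Let $\tilde Z=\rho^{-1}Z$, with its reduced structure. It is closed in $W$. Since $Z$ avoids the zero section, $\tilde Z$ does not meet $u=0$ and is contained in the open subset $W^{\circ}$ where $a\neq0$. On $W^{\circ}$ the morphism $\varphi$ is \'etale and $\rho$ takes values in $Y_U^{\circ}$. We thus have a class $\rho^{\ast}\xi\in H^j_{\tilde Z}(W^{\circ},M)$, and $Z^{\prime}=\varphi(\tilde Z)$ is a closed subset of $V$ which is disjoint from $S^{\prime}\times0$.

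\emph{Step 2: the double points.} The morphism $\tilde Z\rightarrow V$ is finite and unramified, so the complement $D$ of the diagonal in $\tilde Z\times_V\tilde Z$ is closed. Its image $B\subseteq Z^{\prime}$ is the closed set of points with more than one preimage in $\tilde Z$. We claim that $B$ has codimension at least $2j$ in $V$.

A point of $D$ is determined up to finitely many choices by a tuple $(x,x^{\prime},\lambda,u)$ with $x\neq x^{\prime}$. Applying $\rho$ to both factors gives a morphism $D\rightarrow Z\times Z$. On the fiber over $\bigl((x,t),(x^{\prime},t^{\prime})\bigr)$, the equation $\lambda(x-x^{\prime})=\pi(x^{\prime})-\pi(x)$ imposes $d$ independent conditions on $\lambda$. Once $\lambda$ is fixed, the values $u(x)$ and $u(x^{\prime})$ are determined, since $a$ does not vanish on $\tilde Z$. This imposes $2n$ independent conditions on $u$. Hence
\[
\dim D\leq2(d+n-j)+(\dim\Lambda-d)+(\dim H-2n)=\dim V-2j.
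\]

\emph{Step 3: descent.} Over $V_1=V\setminus B$ the morphism $\tilde Z\rightarrow V$ is finite, unramified, and injective on geometric points, so it is a closed immersion. Thus $\tilde Z_1=\tilde Z\setminus\varphi^{-1}B$ is the image of a section of the separated \'etale morphism $W^{\circ}\rightarrow V$ over $Z^{\prime}\setminus B$. It is therefore open and closed in the preimage of $Z^{\prime}\setminus B$ in $W^{\circ}$. Let $W_1$ be obtained from $W^{\circ}\setminus\varphi^{-1}B$ by removing the rest of this preimage. By Nisnevich excision,
\[
\varphi^{\ast}\colon H^j_{Z^{\prime}\setminus B}(V_1,M)\rightarrow H^j_{\tilde Z_1}(W_1,M)
\]
is an isomorphism. Let $\theta_1$ be the class which corresponds to $\rho^{\ast}\xi$.

The obstruction to extending $\theta_1$ to a class $\theta\in H^j_{Z^{\prime}}(V,M)$ lies in $H^{j+1}_B(V,M)$. If $j\geq2$, then $2j>j+1$, so this group is zero by Theorem~\ref{thm:gersten}(a). If $j=1$ and $M=\Gm$, then $\theta_1$ is a divisor on $V_1$ and we let $\theta$ be its closure.

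\emph{Step 4: the pullback.} Let $y=(x,t)$ be a point of $Y_U$. The preimages of $\iota(y)$ in $W$ are the points $\bigl(x^{\prime},\varepsilon(x,-)t\bigr)$ with $x^{\prime}\in X$ and $\pi(x^{\prime})=\pi(x)$. By \eqref{eqn:epsilon}, those with $x^{\prime}\neq x$ are sent to the zero section by $\rho$. Thus $s(y)$ is the only preimage which can lie in $\tilde Z$.

It follows that $\iota$ avoids $B$, that $\iota^{-1}Z^{\prime}=s^{-1}\tilde Z=\sigma^{-1}Z$, and that $s^{-1}W_1$ is an open neighbourhood of $\sigma^{-1}Z$ in $Y_U^{\circ}$. On this neighbourhood we have
\[
\iota^{\ast}\theta=s^{\ast}\varphi^{\ast}\theta_1=s^{\ast}\rho^{\ast}\xi=\sigma^{\ast}\xi,
\]
and (4) follows by excision.
\end{proof}

Restriction to $S^{\prime}\times0$ is an isomorphism on $H^j(-,M)$ and $Z^{\prime}$ is disjoint from $S^{\prime}\times0$. Hence $\theta$ maps to zero in $H^j(V,M)$, that is,
\begin{equation}\label{eqn:boundary}
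\theta=\partial\eta\quad\text{for some}\quad\eta\in H^{j-1}(V\setminus Z^{\prime},M).
\end{equation}

\begin{cor}\label{cor:line_bundles}
If a line bundle $L$ on $Y_U$ is trivial outside of a support $Z$, then $\sigma^{\ast}L$ is trivial.
\end{cor}

\begin{proof}
Let $\ell$ be a generator of $L$ on $Y_U\setminus Z$ and let $\xi\in H^1_Z(Y_U^{\circ},\Gm)$ be its divisor. The class $\eta$ of \eqref{eqn:boundary} is a unit on $V\setminus Z^{\prime}$. Thus $\sigma^{\ast}\ell/\iota^{\ast}\eta$ generates $\sigma^{\ast}L$ outside of $\sigma^{-1}Z$, and its divisor on $Y_U^{\circ}$ is zero. Since $\sigma^{-1}Z\subseteq Y_U^{\circ}$, it extends to a generator on all of $Y_U$.
\end{proof}

\begin{cor}\label{cor:vanishing}
Let $M$ be strictly $\A^1$-invariant, let $j\geq2$, and let $\xi\in H^j_Z(Y_U^{\circ},M)$ for a support $Z$ over $U$. Each point $\tau\in U$ has an open neighbourhood $U_1\subseteq U$ with a support $Z_1\supseteq\sigma^{-1}Z\cap Y_{U_1}$ such that $\sigma^{\ast}\xi$ maps to zero in $H^j_{Z_1}(Y_{U_1}^{\circ},M)$.
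\end{cor}

\begin{proof}
By Theorem~\ref{thm:gersten}(c), the class $\eta$ of \eqref{eqn:boundary} vanishes on an open neighbourhood $O\subseteq V\setminus Z^{\prime}$ of $(\tau,0)$. Hence $\theta$ maps to zero in $H^j_{V\setminus O}(V,M)$. Let $U_1$ be the set of $\tau^{\prime}\in U$ with $(\tau^{\prime},0)\in O$, and let $Z_1$ be the union of $\sigma^{-1}Z$ and $\iota^{-1}(V\setminus O)$, restricted to $U_1$. This is a support by Proposition~\ref{prop:transfer}(2), and the claim follows by pulling back along $\iota$.
\end{proof}

\section{The uniform bound}\label{section:bound}

We now prove statement (U). Fix $r\geq1$ and let $\B$ be the $\A^1$-localization of the classifying space of $\SL_r$. It is a Nisnevich sheaf of pointed spaces on smooth $k$-schemes, and each $\SL_r$-torsor on a smooth scheme $V$ gives a point of $\B(V)$.

\begin{thm}[Morel; Asok--Hoyois--Wendt]\label{thm:representability}
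The space $\B$ has the following properties.
\begin{enumerate}
\item[(a)] If $V$ is smooth and affine, then $\pi_0\B(V)$ is the set of isomorphism classes of $\SL_r$-torsors on $V$.
\item[(b)] If $V=\Spec C$ is smooth and affine, then $\SL_r(C)\rightarrow\pi_1\B(V)$ is surjective. Its kernel consists of the matrices $\gamma(1)$, where $\gamma\in\SL_r(C[v])$ is a matrix in one variable $v$ with $\gamma(0)=1$.
\item[(c)] The homotopy sheaves $\pi_j\B$ are trivial for $j\leq1$ and strictly $\A^1$-invariant for $j\geq2$.
\end{enumerate}
\end{thm}

\begin{proof}
By \cite[Theorems~3.3.4 and~5.1.3]{AHW_I} and \cite[Theorem~3.3.1]{AHW_II}, for affine $V$ the space $\B(V)$ is the realization of the simplicial groupoid of $\SL_r$-torsors on $V\times\Delta^{\bullet}$, and the set of isomorphism classes is constant in the simplicial direction. This gives (a) and (b). They imply the first part of (c), since over a local ring all $\SL_r$-torsors are trivial and $\SL_r$ is generated by elementary matrices. The second part is \cite[Corollary~6.2]{MOREL}.
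\end{proof}

Fix a closed point $\tau\in T$. The pairs $(U,Z)$ of an open neighbourhood $U$ of $\tau$ and a support $Z$ over $U$ form a directed set under shrinking $U$ and enlarging $Z$. For a Nisnevich sheaf of pointed spaces $\mathcal{F}$ we define the pointed set
\[
\Phi(\mathcal{F})=\colim_{(U,Z)}\,\pi_0\operatorname{fib}\bigl(\mathcal{F}(Y_U^{\circ})\rightarrow\mathcal{F}(Y_U^{\circ}\setminus Z)\bigr).
\]
The functor $\Phi$ sends fiber sequences to exact sequences of pointed sets, and $\sigma$ induces a natural endomorphism $\sigma^{\ast}$ of $\Phi$. For an Eilenberg--MacLane sheaf we have $\Phi\bigl(K(M,j)\bigr)=\colim H^j_Z(Y_U^{\circ},M)$.

\begin{prop}\label{prop:nilpotent}
The map $(\sigma^{\ast})^{d+n}$ sends all of $\Phi(\B)$ to the base point.
\end{prop}

\begin{proof}
Let $\B_j$ be the $(j-1)$-connected cover of $\B$. By Theorem~\ref{thm:representability}(c) we have $\B_2=\B$, and for $j\geq2$ there are fiber sequences
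\[
\B_{j+1}\rightarrow\B_j\rightarrow K(\pi_j\B,j)
\]
with $\pi_j\B$ strictly $\A^1$-invariant. By Corollary~\ref{cor:vanishing}, $\sigma^{\ast}$ is zero on $\Phi\bigl(K(\pi_j\B,j)\bigr)$. So $\sigma^{\ast}$ sends $\Phi(\B_j)$ into the image of $\Phi(\B_{j+1})$. Iterating, we find that $(\sigma^{\ast})^{d+n}$ sends $\Phi(\B)$ into the image of $\Phi(\B_{d+n+2})$.

The Nisnevich cohomological dimension of a scheme is at most its dimension, so the sections of $\B_{d+n+2}$ over a smooth scheme of dimension at most $d+n$ form a simply connected space (see \cite[\S 3.1]{MOREL_VOEVODSKY}). Hence $\Phi(\B_{d+n+2})$ is a point.
\end{proof}

\begin{thm}\label{thm:explicit}
Let $c\in R$ be a Jacobian element of dimension $d$. Then $P(c^{2(d+n)+3}t)$ is extended for every projective $R[t_1,\ldots,t_n]$-module $P$.
\end{thm}

\begin{proof}
We may assume that $P$ has constant rank $r\geq1$: for each $r$ we consider the module which agrees with $P$ where the rank is $r$ and which is free of rank $r$ elsewhere. By Quillen patching, it suffices to find for each closed point $\tau\in T$ a neighbourhood $U$ such that $P(c^{2(d+n)+3}t)$ is free on $Y_U$.

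The restriction of $P$ to $t=0$ is free over the semilocal ring of $X$ at $\pi^{-1}(\tau)$, hence over $X_U$ for a small affine neighbourhood $U$. Lifting a basis, we obtain a basis $\beta$ of $P$ outside of a support over $U$. We now rescale three times.

First we replace $P$ by $\sigma^{\ast}P$. By Corollary~\ref{cor:line_bundles}, its determinant is trivial on $Y_U$. We choose a trivialization and adjust one vector of $\beta$ so that $\beta$ has determinant $1$. The pair $(P,\beta)$ is then an $\SL_r$-torsor which is trivialized outside of a support, so it defines an element of $\Phi(\B)$.

Next we pull back along $\sigma^{d+n}$. By Proposition~\ref{prop:nilpotent} this element becomes trivial, so it is trivial at some stage $(U,Z)$ of the colimit. We can assume that $Y_U=\Spec C$ is affine. Since $Z$ is disjoint from the zero section, we can also assume that $Z$ is the zero set of an element $g\in C$ with $g\equiv1$ modulo $(t)$.

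Finally we substitute $ct$ for $t$. This preserves what we have achieved, and in addition $g\equiv1$ modulo $c$. In total we have rescaled by $c^{2+2(d+n)+1}$, so it remains to show that the new module $P$ is free over $C$.

The scheme $\Spec C_c$ is an affine open subset of $Y_U^{\circ}$. Thus $(P,\beta)$ lies in the base component of the fiber of
\[
\B(\Spec C_c)\rightarrow\B(\Spec C_{cg}).
\]
By Theorem~\ref{thm:representability}(a), $P$ has a basis of determinant $1$ over $C_c$. It differs from $\beta$ by a matrix in $\SL_r(C_{cg})$, whose class in $\pi_1\B(\Spec C_{cg})$ comes from $\pi_1\B(\Spec C_c)$ by the long exact sequence of the fiber. By Theorem~\ref{thm:representability}(b), we can change the basis over $C_c$ so that this matrix is $\gamma(1)$ for some $\gamma\in\SL_r(C_{cg}[v])$ with $\gamma(0)=1$.

Since $c$ and $g$ are comaximal, we can use $\gamma$ to glue free modules over $C_c[v]$ and $C_g[v]$ to a projective $C[v]$-module. By Quillen patching it is extended from $C$. Its specialization at $v=0$ is free and its specialization at $v=1$ is $P$, so $P$ is free.
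\end{proof}

\section{Extended modules}\label{section:extended}

We can now prove the two theorems of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:explicit} is the statement (U) assumed in Proposition~\ref{prop:reduction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $d=\dim R$, let $N_0=2(d+2n)+3$, and let $t^{\prime}$ be a second set of $n$ variables. For a projective $R[t]$-module $P$, let $\mathfrak{a}_P$ be the set of $b\in R$ such that $P(t+bt^{\prime})\cong P(t)$ over $R[t,t^{\prime}]$. The substitutions $t\mapsto t+b^{\prime}t^{\prime}$ and $t^{\prime}\mapsto b^{\prime}t^{\prime}$ show that $\mathfrak{a}_P$ is an ideal. Setting $t=0$ shows that $P(bt)$ is extended for all $b\in\mathfrak{a}_P$.

A Jacobian element $b$ of dimension $d$ in $R$ is also a Jacobian element of dimension $d+n$ in $R[t]$, as one sees by adding the $t_i$ to the list $\pi$. Applying Theorem~\ref{thm:explicit} to the module $P(t+t^{\prime})$ over $R[t][t^{\prime}]$, we get $b^{N_0}\in\mathfrak{a}_P$. By Lemma~\ref{lemma:jacobian}(b), the elements $b^{N_0}$ have no common zero on $\Spec R[1/c]$, so the ideal they generate contains some $c^N$. This $N$ does not depend on $P$.
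\end{proof}

Theorem~\ref{thm:main} shows in particular that the Hermite ring conjecture holds for perfect rings. For other rings of characteristic $p$ we get the following substitute. If $P$ is the image of an idempotent matrix over $R[t]$ and $q$ is a power of $p$, we write $P^{[q]}$ for the image of the matrix obtained by raising all coefficients in $R$ to the $q$-th power.

\begin{cor}\label{cor:frobenius}
Let $R$ be any $\Fp$-algebra.
\begin{enumerate}
\item[(a)] For each projective $R[t]$-module $P$, the module $P^{[q]}$ is extended for all sufficiently large $q$.
\item[(b)] If $R=\bigoplus_{i\geq0}R_i$ is graded, then each projective $R$-module becomes extended from $R_0$ after base change along a power of Frobenius.
\end{enumerate}
\end{cor}

\begin{proof}
The colimit $R_{\infty}$ of $R\rightarrow R\rightarrow\cdots$ along Frobenius is perfect. An isomorphism $P\cong P(0)$ over $R_{\infty}[t]$ is defined at a finite stage, which proves (a). For (b) we use the homotopy trick of Swan and Weibel. We apply (a) to the base change of the given module along the homomorphism $R\rightarrow R[v]$ which sends $x\in R_i$ to $xv^i$, and we compare the specializations at $v=0$ and $v=1$.
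\end{proof}

The non-free stably free module of \cite[\S 5]{SCHAEPPI} is defined over a graded ring whose degree zero part is a field, so it becomes free after base change along a power of Frobenius. That module is obtained by Milnor patching along a matrix which does not lift to a polynomial ring. Running the construction backwards, we obtain a statement about matrices.

\begin{cor}
If $R$ is perfect and $r\geq3$, then $\GL_r(R[t])=\GL_r(R)\cdot\mathrm{E}_r(R[t])$, where $\mathrm{E}_r$ denotes the elementary subgroup.
\end{cor}

\begin{proof}
It suffices to consider $\gamma\in\GL_r(R[t])$ with $\gamma(0)=1$. Choose a surjection $R^{\prime}\rightarrow R$ from the perfect closure of a polynomial ring over $\Fp$. The ring $R^{\prime\prime}=R^{\prime}\times_RR^{\prime}$ is perfect. Milnor patching along $\gamma$ gives a projective $R^{\prime\prime}[t]$-module which is free at $t=0$, hence free by Theorem~\ref{thm:main}. This means that $\gamma$ lifts to a matrix $\tilde\gamma\in\GL_r(R^{\prime}[t])$. The matrix $\tilde\gamma(0)^{-1}\tilde\gamma$ is another lift, and it has determinant $1$ because $R^{\prime}$ is reduced. Since $R^{\prime}[t]$ is a filtered union of polynomial rings over $\Fp$, this lift is elementary by Suslin's theorem \cite{SUSLIN_SL}.
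\end{proof}

The next corollary applies to all integral perfectoid rings and to the Witt vectors of perfect rings. We write $R\langle t\rangle$ for the $p$-adic completion of $R[t]$.

\begin{cor}
Let $R$ be a $p$-adically complete ring such that Frobenius is surjective on $R/p$. Then every projective $R\langle t\rangle$-module is extended from $R$.
\end{cor}

\begin{proof}
The ring $\bar R=(R/p)_{\mathrm{red}}$ is perfect, and the kernel of $R\langle t\rangle\rightarrow\bar R[t]$ lies in the Jacobson radical. So projective $R\langle t\rangle$-modules are determined by their reductions to $\bar R[t]$, and Theorem~\ref{thm:main} applies.
\end{proof}

Quillen asked whether projective modules are free over a regular local ring with a regular parameter inverted (see \cite{LI} for recent progress). We obtain an analogue for Laurent series over perfect rings. The passage from Laurent series to polynomials by Weierstrass preparation is taken from \cite{BHATWADEKAR_RAO} and \cite{SCHAEPPI_LAURENT}.

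\begin{cor}
If $R$ is a perfect henselian local ring, then every projective $R((s))$-module is free.
\end{cor}

\begin{proof}
Let $\mathfrak{m}$ be the maximal ideal of $R$ and let $C$ be the henselization of $R[s]$ at $(\mathfrak{m},s)$. Its $s$-adic completion is $R[[s]]$, so by \cite[Corollary~5.4.42]{GABBER_RAMERO} every projective $R((s))$-module comes from a projective $C[1/s]$-module $P$. The module $P$ becomes free after inverting some $b\in C\setminus\mathfrak{m}C$. By Weierstrass preparation for henselian rings, $b$ divides a monic polynomial $G\in R[s]$ of some degree $l$ with $G\equiv s^l$ modulo $\mathfrak{m}$, and we have $R[s]/G\cong C/G$.

Put $v=1/s$ and $g=v^lG(1/v)\in R[v]$. Since $v$ is invertible modulo $g$, the flat homomorphism $R[v]\rightarrow C[1/s]$ is an isomorphism modulo $g$. We can therefore patch $P$ with a free $R[v]_g$-module to obtain a projective $R[v]$-module whose base change is $P$. This module is free by Theorem~\ref{thm:main}.
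\end{proof}

Finally, the homotopy classification of vector bundles extends to perfect base rings with arbitrary singularities.

\begin{cor}
Let $R$ be perfect and let $V$ be a smooth affine $R$-scheme. Then isomorphism classes of vector bundles of rank $r$ on $V$ correspond bijectively to morphisms $V\rightarrow B\GL_r$ in the $\A^1$-homotopy category over $R$.
\end{cor}

\begin{proof}
By \cite[Theorem~5.1.3]{AHW_I}, this holds over any base ring over which isomorphism classes of vector bundles on smooth affine schemes are $\A^1$-invariant. Theorem~\ref{thm:main} says that $R$ is such a ring.
\end{proof}

\end{document}
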